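\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\begin{document}
\title{Periodicity and aperiodicity of tilings of $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We disprove the periodic tiling conjecture in $\R^2$. We also show
that every bounded measurable tile of $\R^2$ has a tiling that is a
finite union of translated lattices with a common non-zero vector.
It follows that the tiling problem is decidable for polygonal sets
with algebraic vertices.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be a bounded measurable set of positive
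measure. We write $\Omega\oplus T=E$ if the translates $\Omega+t$,
$t\in T$, partition $E$ up to null sets. When $E=\R^d$ we call
$\Omega$ a {\it tile\/} and $T$ a {\it tiling\/}. The same notation is
used in a discrete group $G$, where $C$ is called a {\it complement\/}
of $A$ if $A\oplus C=G$. A set is {\it periodic\/} if it is invariant
under a lattice of full rank, {\it 1-periodic\/} if it is invariant
under a non-zero vector, and {\it weakly periodic\/} if it is a finite
disjoint union of 1-periodic sets. The basic question about such
tilings is the following (see \cite{LW}):

\medskip
{\bf Periodic tiling conjecture:} {\it Every tile of $\R^d$ has a
periodic tiling.}

\medskip
This is true for $d=1$ (\cite{LW}, \cite{KL}). Greenfeld and Tao
\cite{GT2} disproved it for large $d$, and a counterexample with $d=3$
has been announced in \cite{O}. The analogue in $\Z^2$ was proved by
Bhattacharya \cite{B} and strengthened in \cite{GT1} and \cite{GT3}.
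In $\R^2$ the conjecture is known for topological disks \cite{K} and
for polygonal sets with rational vertices \cite{D1}. Recently de Dios
Pont, Greb\'{\i}k, Greenfeld and Madrid \cite{D2} showed that an
axis-parallel polygonal tile has a 1-periodic tiling that is a finite
union of translated lattices. They left open the conjecture for these
tiles, as well as the extension of their theorem to arbitrary
polygonal sets and to measurable sets.

\medskip
We settle both questions.

\begin{theorem}\label{counter}
There is a finite union of axis-parallel rectangles that tiles $\R^2$
and has no periodic tiling.
\end{theorem}

\begin{theorem}\label{main}
Let $\Omega$ be any tile of $\R^2$. After a linear change of
coordinates, there are a tiling $T=T_1\sqcup\dots\sqcup T_r$ and real
numbers $\alpha_1,\dots,\alpha_r$ such that each $T_j$ is invariant
under $(0,1)$ and $(1,\alpha_j)$, and each $\Omega+T_j$ is a union of
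vertical lines up to a null set.
\end{theorem}

Thus the conjecture already fails in dimension two. Theorem
\ref{main} extends Bhattacharya's theorem from $\Z^2$ to $\R^2$ with
no regularity assumption on the tile, and by Theorem \ref{counter} one
cannot always take $r=1$.

\begin{cor}\label{cor}
{\rm (a)} Every connected open tile of $\R^2$ has a periodic tiling.

{\rm (b)} There is an algorithm that decides whether a finite union of
polygons with real algebraic vertices tiles $\R^2$.
\end{cor}

Theorem \ref{counter} rests on a statement about simultaneous tilings
of $\Z^2$.

\begin{theorem}\label{finite}
There are positive integers $L,N_1,N_2$ with $\gcd(N_1,N_2)=1$, and
finite sets $A_1,\dots,A_m\subset\Z^2$, such that:
\begin{enumerate}
\item the $A_s$ have a common complement $C_1\sqcup C_2$ in which
$C_j$ is invariant under $L\Z\times N_j\Z$;
\item no common complement of the $A_s$ is invariant under
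$L\Z\times N_1\Z$ or under $L\Z\times N_2\Z$.
\end{enumerate}
\end{theorem}

The main step towards Theorem \ref{main} is the following.

\begin{theorem}\label{weak}
Every tile of $\R^2$ has a weakly periodic tiling.
\end{theorem}

In section 2 we deduce Theorem \ref{counter} from Theorem \ref{finite}
by applying an irrational shear to $C_2$, and in section 3 we prove
Theorem \ref{finite}. Expressing constraints by several tiles, and then
merging these into one tile, is a strategy from \cite{GT2} (see also
\cite{KoM}). A tiling made of two lattices related by an irrational
shear appears in \cite{Bo}. The remaining sections are independent of
these two. Section 4 extends the rigidity phenomenon found by Kenyon
\cite{K} to measurable tiles. Section 5 reduces Theorem \ref{main} to
Theorem \ref{weak}. In section 6 we show that every tiling satisfies a
finite difference equation. This makes the ergodic argument of \cite{B}
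available, and in section 7 we use it to prove Theorem \ref{weak}.

\medskip
Throughout, $\tau_h\phi(x)=\phi(x-h)$ and $\Delta_h=1-\tau_h$. The
finite integer combinations of the $\tau_h$, $h\in\R^2$, form an
integral domain $\RR$. We write $\delta_T=\sum_{t\in T}\delta_t$.

\section{Shearing a discrete tiling}

In this section we assume Theorem \ref{finite}. Put $N=N_1N_2$.
Reducing modulo $L\Z\times N\Z$, we may assume that
$A_s\subset[0,L)\times[0,N)$. All the $A_s$ have the same cardinality.
The sets $A_s+C_1$ and $A_s+C_2$ are complementary. So each is
invariant under both $(0,N_1)$ and $(0,N_2)$, and hence under $(0,1)$.

Fix an irrational $\theta$ with $0<L\theta<1/4$. Let $\sigma_1$ be the
identity, let $\sigma_2(x,y)=(x,y+\theta x)$, and put
$\Lambda_j=\sigma_j(L\Z\times N_j\Z)$. Given
$0=c_0<c_1<\dots<c_m=1$, define
$$f_j=\sum_{s=1}^m\sum_{a\in A_s}\tau_{\sigma_ja}
1_{[c_{s-1},c_s)\times[0,1)}\qquad(j=1,2).$$
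The vertical invariance just noted gives
\begin{equation}\label{two}
f_1*\delta_{\sigma_1C_1}+f_2*\delta_{\sigma_2C_2}=1.
\end{equation}

\begin{lemma}\label{pure}
The $c_s$ can be chosen so that, for $j=1,2$, no locally finite
$\Lambda_j$-invariant set $T$ satisfies $f_j*\delta_T=1$.
\end{lemma}

{\bf Proof.} Put $f_{j,s}=\sum_{a\in A_s}\tau_{\sigma_ja}1_{[0,1)^2}$.
At a frequency $\zeta=(\xi,\eta)$,
$$\widehat f_j(\zeta)=\sum_sb_s\int_{c_{s-1}}^{c_s}e^{-2\pi i\xi x}dx,
\qquad\widehat f_{j,s}(\zeta)=b_s\int_0^1e^{-2\pi i\xi x}dx,$$
where the $b_s$ do not depend on $c=(c_s)$. If the $b_s$ are all equal,
these expressions coincide. Otherwise the first is a non-constant
analytic function of $c$. So for almost every $c$, each zero of
$\widehat f_j$ in the dual lattice of $\Lambda_j$ is a zero of every
$\widehat f_{j,s}$. Moreover $\int f_j=\int f_{j,s}$.

For such $c$, a set $T$ as in the statement would satisfy
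$f_{j,s}*\delta_T=1$ for all $s$. Then for almost every $x$ the
function $g\mapsto(1_{[0,1)^2}*\delta_T)(x+\sigma_jg)$ on $\Z^2$ would
be the indicator of a common complement of the $A_s$. It is invariant
under $L\Z\times N_j\Z$, which is impossible. $\Box$

\medskip
{\bf Proof of Theorem \ref{counter}.} Choose an integer $M$ with
$M\equiv0\pmod{N_1}$ and $M\equiv1\pmod{N_2}$. Let $f_0$ be the sum,
over all $s$ and $(x,y)\in A_s$, of the indicators of the two
rectangles
$$[x+c_{s-1},x+c_s)\times[y+\theta x,y+1),\qquad
[x+c_{s-1},x+c_s)\times[y+M,y+M+\theta x).$$
Then $f_0*\delta_{\Lambda_j}=f_j*\delta_{\Lambda_j}$ for $j=1,2$.

Choose $k\ge1$ with $|1-kL\theta|<1/4$. Consider the following eight
pairs $(\lambda_1,\lambda_2)\in\Lambda_1\times\Lambda_2$, where
$l=0,1,2,3$:
\begin{equation}\label{pairs}
\begin{aligned}
\lambda_1&=(L,\,lN),&\lambda_2&=(-L,\,-L\theta-lN);\\
\lambda_1&=(kL,\,M+lN),\quad&\lambda_2&=(-kL,\,-kL\theta+1-M-lN).
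\end{aligned}
\end{equation}
Each sum $\lambda_1+\lambda_2$ is a non-zero vertical vector of length
less than $1/4$. To each pair we assign five small axis-parallel
rectangles $Q$, so that the eighty sets $Q$ and
$Q+\lambda_1+\lambda_2$ are disjoint and lie in $\{f_0\ge1\}$. We also
require the $160$ endpoints of the intervals defining the $Q$'s to be
linearly independent over $\Q$ modulo the field
$\mathbb F=\Q(\theta,c_1,\dots,c_m)$. Put
$$f=f_0-\sum_Q\Delta_{\lambda_1}\Delta_{\lambda_2}1_Q.$$
This function takes non-negative integer values, and
$f*\delta_{\Lambda_j}=f_j*\delta_{\Lambda_j}$. By (\ref{two}),
$f*(\delta_{\sigma_1C_1}+\delta_{\sigma_2C_2})=1$. Hence $f$ is the
indicator of a tile, which is a finite union of axis-parallel
rectangles.

Suppose this tile has a tiling $T$ that is invariant under a lattice
$\Lambda$. The distribution $g=\partial_x\partial_yf$ is a finite sum
of point masses, and $g*\delta_T=0$. Let $W=\mathbb F^2+\Q\Lambda$. For
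a coset $\gamma$ of $W$, let $g_\gamma$ and $\nu_\gamma$ be the
restrictions of $g$ and $\delta_T$ to $\gamma$. Only finitely many of
them are non-zero. Restrict the equation $g*\delta_T=0$ to each coset
and take Fourier coefficients on $\R^2/\Lambda$. At each frequency
$\zeta$ we obtain
$$\Big(\sum_\gamma\widehat g_\gamma(\zeta)[\gamma]\Big)
\Big(\sum_\gamma\widehat\nu_\gamma(\zeta)[\gamma]\Big)=0$$
in the complex group ring of $\R^2/W$. This group is torsion-free, so
one of the two factors vanishes. Therefore $g_\gamma*\delta_T=0$ for
every $\gamma$.

Consider the set formed by $0$ and the vertices of the $Q$'s, and those
differences of its elements that lie in $W$. Since
$\dim_\Q W/\mathbb F^2\le2$, these differences are spanned modulo
$\mathbb F^2$ by at most two of them. By independence they involve at
most four rectangles in all. So each pair in (\ref{pairs}) has a
rectangle with a vertex $z$ that is congruent modulo $W$ neither to $0$
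nor to any other vertex. Then
$g_{z+W}=\pm\Delta_{\lambda_1}\Delta_{\lambda_2}\delta_z$. We conclude
that $\Delta_{\lambda_1}\Delta_{\lambda_2}\delta_T=0$ for all eight
pairs.

Since $\theta$ is irrational, $\Q\Lambda_1\ne\Q\Lambda_2$. Suppose
first that $\Q\Lambda\ne\Q\Lambda_2$. Then $\Q\Lambda\cap\Lambda_2$
lies on a line through $0$, so $\lambda_2\notin\Q\Lambda$ for at least
three pairs in each row of (\ref{pairs}). For these pairs
$\Delta_{\lambda_1}\delta_T$ has locally finite support and is
invariant under the non-discrete group $\Lambda+\Z\lambda_2$, so it is
zero. It follows that $T$ has the periods $(0,N)$, $(L,0)$ and $(0,M)$,
which generate $\Lambda_1$. In the same way, if
$\Q\Lambda\ne\Q\Lambda_1$ then $T$ has the periods $(0,N)$,
$(L,L\theta)$ and $(0,1-M)$, which generate $\Lambda_2$.

Thus $T$ is $\Lambda_j$-invariant for some $j$, and then
$f_j*\delta_T=f*\delta_T=1$. This contradicts Lemma \ref{pure}. $\Box$

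\section{The discrete construction}

Choose sixteen distinct odd primes $p_i,p_i^0,p_i^+,p_i^-$
$(1\le i\le4)$, with product $n$, and four distinct primes
$r_i\equiv1\pmod n$. Write $\Z_q=\Z/q\Z$. When convenient, residues are
read as integers in $[0,q)$. Put
$$P=\prod_{p\mid n}\Z_p^2,\qquad
G=\prod_{i=1}^4(\Z_{r_i^2}\times\Z_{r_i})\times P.$$
In each of the twenty factors we call the first coordinate horizontal
and the second vertical. Collecting the coordinates of each kind gives
$G=\Z_L\times\Z_N$. Let $V_i\subset\Z_N$ be the subgroup of order
$r_ip_ip_i^0p_i^+p_i^-$, and put $N_1=|V_1||V_2|$ and $N_2=|V_3||V_4|$.

We will construct a family of subsets of $G$ with a common complement
$C_1\sqcup C_2$, where $C_1$ is invariant under $V_3+V_4$ and $C_2$
under $V_1+V_2$. We will also show that no common complement is
invariant under either of these groups. Lifting to $\Z^2$ then gives
Theorem \ref{finite}.

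Let $K_i=r_i\Z_{r_i^2}$ and $K=\prod K_i$. Then $G/K=X\times P$, where
$X=\prod X_i$ and $X_i=\Z_{r_i}^2$ has coordinates $(y_i,v_i)$. An
affine line in $\Z_p^2$ is {\it axial\/} if it is horizontal or
vertical, and {\it slanted\/} otherwise. A {\it line field\/} assigns
an axial line $\ell_p(u)\subset\Z_p^2$ to each $u\in X$ and each
$p\mid n$. Its {\it state\/} at $u$ is the list of the directions of
these sixteen lines. A set $C\subset G$ {\it lies over\/} the line
field if it maps bijectively onto
$$\Big\{(u,z)\in X\times P:z\in\prod_p\ell_p(u)\Big\}.$$
Let $S_p=\{(t,-t)\}\subset\Z_p^2$ and $S=\prod S_p$. In the next two
lemmas the sets are described in $G/K$, and are to be replaced by their
preimages in $G$.

\begin{lemma}\label{field}
There is a family of subsets of $G$ whose common complements are
exactly the sets lying over line fields.
\end{lemma}

{\bf Proof.} Take the subsets $(S\setminus S_p)\cup\ell$ of $P$, where
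$p\mid n$ and $\ell\subset\Z_p^2$ is a slanted line. One of them is
$S$. It suffices to show that their common complements $B$ in $P$ are
the products of axial lines. Such a product is a complement of $S$, and
it satisfies $\ell\oplus B=S_p\oplus B$. So it is a common complement.

Conversely, let $B$ be a common complement. Then $|B|=n$ and
$1_\ell*1_B=1_{S_p}*1_B\le1$. So within a coset of $\Z_p^2$ all slanted
lines contain the same number of points of $B$, either none or one. By
Fourier expansion, $1_B$ on this coset is a function of the first
coordinate plus a function of the second. As $1_B$ takes at most two
values, one of these is constant. Thus $B$ meets each coset of $\Z_p^2$
in an axial line or not at all.

Start from a point of $B$ and take its line for a prime $p$. Through
each point of that line take the line for a second prime, and so on.
This produces $n$ distinct points, and hence all of $B$. So the
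projection of $B$ to $\Z_p^2$ is an axial line. As $p$ was arbitrary
and $|B|=n$, the set $B$ is the product of these lines. $\Box$

\begin{lemma}\label{express}
For each of the following conditions there is a set $A\subset G$ such
that a set lying over a line field is a complement of $A$ if and only
if the field satisfies the condition:
\begin{enumerate}
\item $\ell_p(u+g)=\ell_p(u)$ for all $u$, where $p$ and $g\in X$ are
given;
\item a given state does not occur.
\end{enumerate}
\end{lemma}

{\bf Proof.} For (1), put $S'=\prod_{q\ne p}S_q$ and
$A=(S\setminus S')\cup(S'+g)$. Over $u$, the translates of
$S\setminus S'$ cover once the points whose $p$-component is outside
$\ell_p(u)$. The translates of $S'+g$ cover once the points whose
$p$-component is in $\ell_p(u-g)$. This proves (1).

For (2), name the two coordinates on $\Z_p^2$ as $x_p,x_p'$, in such a
way that $x_p$ is constant along the direction in the given state.
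Order the primes cyclically, and let $\bar p$ be the predecessor of
$p$. Let $A\subset P$ be the set of $n$ points satisfying, for all $p$,
$$x_p=x_p'+1\ \mbox{ if }x'_{\bar p}=0,\qquad
x_p=x_p'\ \mbox{ otherwise}.$$
A product of axial lines is a complement of $A$ exactly when the
sixteen coordinates that are constant on it separate the points of $A$.
For the given state these are the $x_p$, which do not separate
$x'=(0,\dots,0)$ from $x'=(1,\dots,1)$. For any other state they
include some $x'_p$, and we recover all of $x'$ by going once around
the cycle. $\Box$

\medskip
For $p\in\{p_i^0,p_i^+,p_i^-\}$, let $H_p$ be the subgroup of $G$
generated by the element $(r_i,-1)\in\Z_{r_i^2}\times\Z_{r_i}$, the
groups $K_j$ with $j\ne i$, the horizontal axis of $\Z_p^2$, and the
groups $S_q$ with $q\ne p$.

\begin{lemma}\label{count}
Suppose a complement $C$ of $H_p$ lies over a line field. Then every
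coset of $X_i$ contains a point $u$ at which $\ell_p(u)$ is vertical.
\end{lemma}

{\bf Proof.} Each coset of $H_p+K_i$ contains exactly $r_i$ points of
$C$. Such a coset lies over a line of $X$ in the $v_i$-direction. A
point $u$ of this line with $\ell_p(u)$ horizontal contributes either
$0$ or $p$ points. Since $p\nmid r_i$, not all points of the line are
of this kind. $\Box$

\medskip
We now build the complement $C_1\sqcup C_2$. Define four sets of
vectors $y=(y_1,\dots,y_4)$ by
\begin{align*}
Z_1&=\{y_2\ne0\},&Z_2&=\{y_1\ge2\}\cup\{y_3=y_1,\ y_4=0\},\\
Z_3&=\{y_1\le1,\ y_2=0,\ y_4\ne0\},&
Z_4&=\{y_1\le1,\ y_2=0,\ y_3\ne y_1\}.
\end{align*}
Membership in $Z_i$ does not depend on $y_i$, and $Z_3\cup Z_4$
consists of the vectors outside $Z_1\cup Z_2$. Let $i\mapsto i'$ be the
permutation $(12)(34)$. There are residues $k_i^\pm(y)$, independent of
$y_i$, such that for $y\in Z_i$,
\begin{equation}\label{k}
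y_i=k_i^+(y)\ \Rightarrow\ y\in Z_{i'},\qquad
y_i=k_i^-(y)\ \Rightarrow\ y\notin Z_{i'}.
\end{equation}
Indeed, take $k_1^+=k_3^+=2$, $k_2^+=k_4^+=1$, $k_2^-=k_4^-=0$,
$k_3^-=y_1$ and $k_1^-\in\{0,1\}\setminus\{y_3\}$.

For $t\in\Z_{r_i}$, let $\lambda_p(t)\subset\Z_p^2$ be the vertical
axis if $t=0$, and the line $\Z_p\times\{t-1\}$ if $1\le t<r_i$. The
{\it model field\/} is defined as follows. If $y\notin Z_i$, the four
lines attached to $p_i,p_i^0,p_i^\pm$ are the vertical axes. If
$y\in Z_i$, then $\ell_{p_i}(u)$ is the horizontal axis and
$$\ell_{p_i^0}(u)=\lambda_{p_i^0}(v_i),\qquad
\ell_{p_i^\pm}(u)=\lambda_{p_i^\pm}\big(v_i-y_i+k_i^\pm(y)\big).$$

For $z\in P$, let $w_p(z)\in[0,p)$ be the sum modulo $p$ of the two
coordinates of $z_p$. Let $C$ be the set lying over the model field in
which the point over $(u,z)$ has $\Z_{r_i^2}$-coordinate
$y_i+r_i\kappa_i$, where
$$\kappa_i=1_{Z_i}(y)\big(w_{p_i^0}(z)+w_{p_i^+}(z)+w_{p_i^-}(z)\big).$$
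The part of $C$ where $y\notin Z_i$ is $V_i$-invariant. So the parts
$C_1$ and $C_2$ of $C$ lying over $Z_1\cup Z_2$ and $Z_3\cup Z_4$ have
the required invariance.

\begin{lemma}\label{model}
The set $C$ is a complement of each $H_p$.
\end{lemma}

{\bf Proof.} A coset of $H_p$ is specified by $y$, the $v_j$ with
$j\ne i$, the $w_q$ with $q\ne p$, the vertical coordinate $c\in[0,p)$
of $z_p$, and the value of $\kappa_i+v_i$ modulo $r_i$. Fix all these
data except the last. We must show that the last takes each value once
on the corresponding points of $C$.

For each $v_i$, the components $z_q$ with $q\ne p$ are uniquely
determined. If $y\notin Z_i$ then so is $z_p$, and $\kappa_i=0$, so the
claim is clear. If $y\in Z_i$, let $t$ be the argument of $\lambda_p$
in the model field. Then $\kappa_i+v_i$ differs from $t+w_p$ by a
constant. For $t=0$ there is one point, and it has $t+w_p=c$. The
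remaining points have $t=c+1+jp$ with $0\le j<(r_i-1)/p$, and
arbitrary $w_p\in[0,p)$. They give each of the values
$c+1,\dots,c+r_i-1$ once. $\Box$

\medskip
{\bf Proof of Theorem \ref{finite}.} Our family consists of the sets
from Lemma \ref{field}, the twelve groups $H_p$, and the sets from
Lemma \ref{express} that express the following conditions:
\begin{enumerate}
\item $\ell_{p_i}$ is invariant under $X_i$, $\ell_{p_i^0}$ under
$(1,0)\in X_i$, and $\ell_{p_i^\pm}$ under $(1,1)\in X_i$;
\item every state that occurs also occurs in the model field.
\end{enumerate}
The model field satisfies these conditions, so $C$ is a common
complement.

Now take any common complement, with its line field. Let $U_i$ be the
set of $u$ for which $\ell_{p_i}(u)$ is horizontal. By (1), $U_i$ is
$X_i$-invariant, and by (2) the four sets $U_i$ cover $X$.

Consider a coset of $X_i$ contained in $U_i$. By Lemma \ref{count} and
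(1), it contains a row $v_i=\mbox{const}$ on which $\ell_{p_i^0}$ is
vertical, and a diagonal $v_i-y_i=\mbox{const}$ on which $\ell_{p_i^+}$
is vertical. Let $u$ be their common point. A point of the model field
with the same state as $u$ has $y\in Z_i$, $v_i=0$ and $y_i=k_i^+(y)$.
By (\ref{k}) it follows that $u\in U_{i'}$. Using $p_i^-$ instead gives
a point outside $U_{i'}$. So every coset of $X_i$ in $U_i$ meets both
$U_{i'}$ and $X\setminus U_{i'}$.

Suppose the common complement is invariant under $V_3+V_4$. Then $U_3$
and $U_4$ are empty. A coset of $X_1+X_2$ is therefore covered by $U_1$
and $U_2$. As these are unions of rows and of columns respectively, the
coset lies in one of them, say $U_i$. By the last paragraph it meets
$U_{i'}$, so it contains a coset of $X_{i'}$ lying in $U_{i'}$. That
coset meets $X\setminus U_i$, a contradiction. Invariance under
$V_1+V_2$ is excluded in the same way. $\Box$

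\section{Local rigidity}

From now on $\Omega$ is an arbitrary tile of $\R^2$, contained in the
open disk of radius $D$ about $0$, and $f=1_\Omega$. Relations between
measurable sets are understood up to null sets. Small translates of
$\Omega$ overlap $\Omega$, so tilings are uniformly separated.
Convergence of measures is against compactly supported continuous
functions, and $A_k\to A$ means $\delta_{A_k}\to\delta_A$. The tilings
form a compact metrizable space.

Let $v$ be a unit vector. Adapting a term from \cite{D2}, we call a
subset $A$ of a tiling a {\it $v$-plate\/} if $\Omega+A$ is invariant
under $\R v$. It is {\it proper\/} if it is neither empty nor the whole
tiling. Sliding a $v$-plate along $v$ produces another tiling. The set
of all plates is compact, and it contains all tilings.

We start with a local form of the dilation lemma (\cite[Proposition
3.1]{B}, \cite{KS}).

\begin{lemma}\label{dil}
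Let $p=\sum_{l=1}^mc_l\tau_{a_l}\in\RR$, with distinct $a_l$, non-zero
$c_l$ and $\sum|c_l|\le C$. Put $q=C!$. If $\phi$ is $\{0,1\}$-valued
and $p\phi=0$, then
$$\prod_{l=2}^m\Delta_{q(a_l-a_1)}\phi=0.$$
If $p\phi=0$ holds only almost everywhere on a disk, so does the
conclusion after the radius is reduced by $O_C(\max|a_l|)$.
\end{lemma}

{\bf Proof.} Put $p^{(r)}=\sum c_l\tau_{ra_l}$. For a prime $r>C$ we
have $p^r\equiv p^{(r)}\pmod r$ and $|p^{(r)}\phi|<r$, so
$p^{(r)}\phi=0$. Iterating, $p^{(1+jq)}\phi=0$ for $0\le j<m$. Now
combine these equations, using as multipliers the coefficients of the
polynomial $\prod_{l\ge2}(X-\tau_{qa_l})$. $\Box$

\begin{lemma}\label{pde}
Let $E_1,\dots,E_n$ be measurable sets that partition an open disk $B$.
Suppose that $u_i^k\to0$ as $k\to\infty$, that $u_i^k\ne u_j^k$ for
$i\ne j$, and that for every $k$ the sets $E_i+u_i^k$ also partition
$B$. Then some product of directional derivatives annihilates every
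$1_{E_i}$ on $B$. If all $u_i^k$ lie in $\R w$, then a power of
$\partial_w$ does so.
\end{lemma}

{\bf Proof.} For any $k_0$, the vectors $(\tau_{u_i^k})_{i\le n}$ with
$k\ge k_0$ have rank $n$ over $\RR$. Otherwise
$\sum c_i\tau_{u_i^k}=0$ for all $k\ge k_0$, with fixed $c_i\in\RR$ not
all zero. Cancellation would force some $u_i^k-u_j^k$ with $i\ne j$
into a fixed finite set, which is impossible for large $k$.

So there are $k_1,\dots,k_n\ge k_0$ with
$p=\det(\tau_{u_i^{k_j}})\ne0$. By Cramer's rule each $p1_{E_i}$ is
constant on a slightly smaller disk. Apply Lemma \ref{dil} to
$\Delta_hp$, with $C=2\cdot n!$ and a small $h\ne0$, taken in $\R w$ in
the second case. We obtain an annihilating product of boundedly many
differences, whose steps tend to $0$ as $k_0\to\infty$ and $h\to0$.
Divide by the lengths of the steps and pass to a subsequential limit.
$\Box$

\begin{lemma}\label{ridge}
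Under the same hypotheses, each point of $B$ has a neighbourhood on
which $\partial_v1_{E_i}=0$ for some $v\ne0$ and all $i$.
\end{lemma}

{\bf Proof.} Let the point be $0$. The function $a=(1_{E_i})_i$ takes
values in the standard basis $e_1,\dots,e_n$. We have
$\prod_{v\in V}\partial_v^ma=0$ for some $m$ and a finite set $V$ of
pairwise non-parallel vectors. For $w\ne v$ the operator $\partial_w$
maps $\ker\partial_v^m$ onto itself, as one sees by using $v$ and $w$
as coordinate axes. By induction on $|V|$, we get $a=\sum a_v$ for
distributions $a_v$ with $\partial_v^ma_v=0$.

The $a_v$ are locally bounded. To see this, let $S_w$ denote averaging
along $w$ against a smooth probability density with small support. Then
$(1-S_w)^ma_w=0$, and $S_wa_v$ is smooth for $w\ne v$. Hence $a_v$
differs from $\prod_{w\ne v}(1-S_w)^ma$ by a smooth function.

Fix $v$. Work in a small box about $0$, in coordinates $(s,t)$ with
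$\partial_t=\partial_v$. The functions $a_v(s,\cdot)$ form a bounded
family of polynomials of degree less than $m$. The function $H=a-a_v$
is a sum of terms $s^jg(t+cs)$ with $g$ bounded. So $H(s,\cdot)$ depends
continuously on $s$ in $L^1$, and smoothly as a distribution.

Call $s_0$ {\it singular\/} if $a_v(s,\cdot)$ has two distinct
essential cluster values $P,P'$ as $s\to s_0$. Then both
$P+H(s_0,\cdot)$ and $P'+H(s_0,\cdot)$ take values in the basis. The
polynomial $P-P'$ must be a constant $e_i-e_j$, and this forces
$P+H(s_0,\cdot)=e_i$. Thus at a singular $s_0$ every cluster value of
$a(s,\cdot)$ is constant, and $\partial_t^mH(s_0,\cdot)=0$.

Suppose that singular values accumulate at $0$ for some $v$. By Rolle's
theorem, $\partial_t^mH=\partial_t^ma$ vanishes to infinite order at
$s=0$. It is annihilated by $\prod_{w\ne v}\partial_w^m$, and each $w$
is transverse to the line $s=0$. Removing these factors one at a time
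shows that $\partial_t^ma=0$ near $0$. As $a$ has finitely many values,
$\partial_va=0$ there.

Otherwise, near $0$ each $a_v$ has a continuous version off $\R v$. So
$a$ is constant on the sectors cut out by these lines. If $a$ jumps
across $\R v$, then $0$ is singular for $v$. Hence $a$ has a single
value along the whole of each side of this line. Suppose there are at
least two such lines. Take a sector between consecutive ones, with
value $e_i$, and let $e_j$ be the value on the opposite sector. Then
both lines separate $E_i$ from $E_j$. For large $k$ the non-zero vector
$u_i^k-u_j^k$ must be parallel to both lines, since otherwise the
translates would overlap or leave a gap. This is impossible. So there
is at most one such line, and the lemma follows. $\Box$

\begin{theorem}\label{rigid}
Let $T^k=J_1^k\sqcup\dots\sqcup J_r^k$ be tilings partitioned into
$v_k$-plates, with $J_j^k\to J_j$. After passing to a subsequence,
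there are a unit vector $v$, partitions of the $J_j$ into non-empty
$v$-plates $I$, called clusters, and vectors $u_I^k\to0$, such that:
\begin{enumerate}
\item on any given disk, $J_j^k=\bigcup_{I\subset J_j}(I+u_I^k)$ for
large $k$;
\item for $I\ne I'$ and large $k$, the vector $u_I^k-u_{I'}^k$ lies in
$\R v$, and it is non-zero if $I$ and $I'$ lie in the same $J_j$;
\item if two of the $J_j$ are non-empty, then $v_k=\pm v$ for large
$k$.
\end{enumerate}
\end{theorem}

{\bf Proof.} First let $r=1$. For $t\in J_1$, let $t+u_t^k$ be a
nearest point of $T^k$. By diagonalization, any two of the sequences
$u_t^k$ are eventually equal or eventually distinct. Define the
clusters by eventual equality, and put $E_I=\Omega+I$. Lemma
\ref{ridge} applies on every disk.

Let $Z$ be the closed set of points having no neighbourhood inside a
single $E_I$. At a point of $Z$ the direction given by Lemma
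\ref{ridge} is unique. It is locally constant on $Z$, and $Z$ contains
a segment in this direction about the point. Hence $Z$ is a union of
full lines, no two of which cross. If $v$ is their direction, every
cluster is a $v$-plate.

Replacing the $u_I^k$ by their projections to $v^\perp$ does not change
the sets $E_I+u_I^k$. Pass to a further subsequence, and group the
clusters by eventual equality of these projections. By the last
assertion of Lemma \ref{pde}, the region covered by each group is also
invariant under $v^\perp$. So there is only one group, which proves
(2).

For general $r$, slide each $J_j^k$ along $v_k$ by an amount tending to
$0$. Choose these amounts generically, so that points in different
$J_j$ have different displacements. Apply the case $r=1$ and then undo
the slides. This gives (1). By (1), the $v_k$-invariant set
$\Omega+J_j^k$ is also $v$-invariant on a large disk, which gives (3).
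Finally, (3) shows that undoing the slides preserves (2). $\Box$

\begin{cor}\label{plates}
{\rm (a)} Proper plates occur in only finitely many directions.

{\rm (b)} If the $A_k$ are plates and $1_{A_k}\to1_A$ pointwise, then
$A$ is a plate.
\end{cor}

{\bf Proof.} If $A\subset T$ is proper, there are $t\in A$ and
$t'\in T\setminus A$ with $|t-t'|\le2D$. Translate $t$ to $0$. Then (a)
follows from compactness and (3). In (b), a subsequence of the $A_k$
converges as measures. The set $A$ is either empty or the cluster of
this limit whose displacement is eventually zero. $\Box$

\section{Reduction to weak periodicity}

In this section we assume Theorem \ref{weak}.

\begin{lemma}\label{paste}
Let $\Omega\oplus A=E$, let $\xi$ be a linear form of norm one, and let
$\xi(b)>D$. Suppose that $E-b=E$, and that $A-b$ agrees with $A$ on the
strip $|\xi|\le D$. Then the set
$A'=(A\cap\{0\le\xi<\xi(b)\})+\Z b$ satisfies $\Omega\oplus A'=E$.
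\end{lemma}

{\bf Proof.} The sets $A'$ and $A$ agree where $-D\le\xi<\xi(b)+D$. So
$f*\delta_{A'}=1_E$ where $0\le\xi<\xi(b)$, and both sides are
$b$-periodic. $\Box$

\begin{prop}\label{aligned}
There is a tiling that is a finite disjoint union of cosets of
lattices, such that the sum of these lattices has discrete image under
some non-zero linear form.
\end{prop}

{\bf Proof.} Start with a weakly periodic tiling whose pieces have
periods $h_1,\dots,h_m$. Consider tilings equipped with a partition
into $h_i$-periodic sets $T_{ij}$ $(i\le m,\ j\le r)$, subject to two
conditions. The sets $J_j=\bigcup_iT_{ij}$ are plates in a common
direction, and each $J_j$ meets every closed disk of radius
$2D+\max|h_i|$. Such partitions exist for $r=1$, and uniform separation
bounds $r$. Take $r$ maximal.

These partitions form a compact translation-invariant space. Choose a
vector $a$ that is parallel to no $h_i$ and to no direction of a proper
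plate. By Birkhoff's recurrence theorem there are a partition and
integers $n_k\to\infty$ with $T_{ij}-n_ka\to T_{ij}$ for all $i,j$.
Apply Theorem \ref{rigid}. For $t\in T_{ij}$, the points $t$ and
$t+h_i$ eventually have the same displacement. So each $I\cap T_{ij}$
is $h_i$-periodic, and for large $k$
\begin{equation}\label{return}
T_{ij}-n_ka=\bigcup_I\big((I\cap T_{ij})+u_I^k\big)
\end{equation}
on any given strip parallel to $h_i$. If there is only one cluster, we
choose $v$ parallel to no $h_i$.

Suppose a cluster $I$ meets some $T_{ij}$ with $h_i\notin\R v$. Then
$\Omega+I$ contains a translate of $\Omega+\Z h_i$ and is
$\R v$-invariant. So $I$ meets every closed disk of radius $2D+|h_i|$.
By the maximality of $r$, each $J_j$ has at most one such cluster,
which we call $I_j$. Fix a large $k$ and put $b_j=n_ka+u_{I_j}^k$.

For a direction $w$ different from that of $v$, let $A$ be the union of
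the $T_{ij}$ with $h_i\in\R w$, and put $E=\Omega+A$. By
(\ref{return}), $A-b_j$ agrees with $A$ on a wide strip parallel to
$w$. Since $J_j$ is a $v$-plate,
$$\Delta_v\prod_{h_i\notin\R w}\Delta_{h_i}1_E=0.$$
The function $1_E-1_{E-b_j}$ satisfies the same equation and vanishes
on a wide strip transverse to all the steps. So it vanishes
identically. By Lemma \ref{paste}, we obtain a new tiling in which each
$T_{ij}$ with $h_i\notin\R v$ is replaced by a set invariant under the
lattice $\Z h_i+\Z b_j$.

If there is only one cluster, the new tiling has period $b_1$.
Otherwise each $I_j$ is a proper $v$-plate, and the tiles of a replaced
piece lie inside $\Omega+I_j$. So the lattice of a non-empty replaced
piece cannot project densely along $v$. Its projection is therefore
discrete, and it contains a non-zero vector parallel to $v$. Moreover,
all the $b_j$ have the same non-zero projection. In either case all
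pieces of the new tiling have periods in one direction, which we call
vertical.

Now repeat the construction with these vertical periods $h_i$. If there
are several clusters and $v$ is not vertical, then every piece is
replaced and the proposition is proved. In the remaining case, let
$T=\bigcup T_{ij}$ be the recurrent tiling. The horizontal component of
$u_I^k$ in (\ref{return}) is then independent of $I$.

Put $F(x)=\int f(x,y)\,dy$. Let $\rho$ be the measure on $\R$ whose
mass at $x$ is the density of $T$ on the vertical line over $x$. It has
locally finite support, and $F*\rho=1$. By (\ref{return}) there is
$L\ne0$ such that $\rho-\tau_L\rho$ vanishes on an interval of length
greater than $2D$. The parts of $\rho-\tau_L\rho$ on the two sides of
this interval are separately annihilated by $F$. Taking Laplace
transforms shows that they vanish. Thus $\rho$ is $L$-periodic.

Join two points $x,x'$ of the support of $\rho$ if
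$\tau_xF\cdot\tau_{x'}F$ is not almost everywhere zero. The vertical
plates of $T$ are exactly the parts of $T$ lying over unions of
components of this graph. Translation by $L$ permutes the components
with finitely many orbits. After replacing $L$ by a multiple, it fixes
each infinite component, and there are finitely many of these.

Replace the partitioned tiling by a recurrent point of its orbit
closure under $(L,0)$. This does not change $\rho$. The displacements
in Theorem \ref{rigid} are now vertical, so the clusters are vertical
plates. Let $A$ be the part of $T$ over an infinite component. It lies
in one cluster. So $A-b$ agrees with $A$ on a wide vertical strip, for
some $b$ whose horizontal component is a large multiple of $L$. The set
$\Omega+A$ is $b$-invariant, so Lemma \ref{paste} replaces $A$ by a
$b$-periodic set. Finally, in each orbit of finite components, keep the
part of $T$ over one component and use its translates by $\Z(L,0)$ over
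the others. All pieces keep their vertical periods, so the resulting
tiling is as required. $\Box$

\medskip
{\bf Proof of Theorem \ref{main}.} After passing to sublattices and
changing coordinates, the lattices in Proposition \ref{aligned} have
bases of the form $(1,\alpha),(0,\beta)$. We may assume that any two of
the $\beta$'s are equal or incommensurable. Let $E_\beta$ be the region
covered by the pieces with a given $\beta>0$.

Two non-null subsets of $\R$ with incommensurable periods overlap.
Hence $E_\beta=S_\beta\times\R$ for some $S_\beta$. Integrating
vertically gives $F*\rho_\beta=\beta1_{S_\beta}$, where $\rho_\beta$ is
a non-empty finite sum of unit masses on $\R/\Z$. It follows that
$$\beta\,1_{S_\beta}*\rho_{\beta'}=\beta'\,1_{S_{\beta'}}*\rho_\beta
\quad\mbox{on }\R/\Z.$$
Both convolutions are integer-valued and non-zero, so $\beta/\beta'$ is
rational. Thus there is only one $\beta$.

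Passing to sublattices and rescaling again, we obtain
$T=\bigsqcup T_j$, where $T_j$ is invariant under $(0,1)$ and
$(1,\alpha_j)$, and the $\alpha_j$ are distinct modulo $\Q$. For
$i\ne j$, the set $\Omega+T_i$ is disjoint from $\Omega+T_j+(0,s)$ for
all $s\in\Z+(\alpha_i-\alpha_j)\Z$, and hence for all real $s$. So each
$\Omega+T_j$ is vertically invariant. $\Box$

\medskip
{\bf Proof of Corollary \ref{cor}.} (a) Take the tiling given by
Theorem \ref{main}. We may assume that two of the $T_j$ are non-empty.
The projection of $\Omega$ is an interval, so the tiles over a
component of the graph above cover a set $S\times\R$ with $S$ an
interval. This set lies in one $\Omega+T_j$, whose projection is
periodic and not conull. So $S$ is bounded. We have tiled a strip with
a vertical period, and repeating the strip gives a periodic tiling.

(b) We use Wang's method of running two searches in parallel, as in
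\cite{B} and \cite{D2}. If $\Omega$ does not tile, then by compactness
there is $n$ such that no packing by translates covers $[-n,n]^2$. If
$\Omega$ tiles, Theorem \ref{main} describes a tiling by a matrix, its
inverse, the $\alpha_j$ and finitely many coset representatives. For
some $n$ there are at most $n$ parameters, all bounded by $n$. To verify
such a description, it suffices to check on $[0,1]^2$ that the functions
$f*\delta_{T_j}$ are independent of $y$ and have sum one. For fixed
$n$, both assertions involve boundedly many polygons. So they are
first-order sentences over the real algebraic numbers, and these are
decidable by Tarski's theorem. $\Box$

\section{Spectral analysis}

The {\it mass\/} of a function $\omega$ on the plane, or on a line, is
the supremum of $\sum_{x\in B}|\omega(x)|$ over open unit disks $B$. A
function of finite mass is identified with the measure
$\sum\omega(x)\delta_x$. Its {\it spectrum\/} is the support of the
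Fourier transform of this measure.

We will use the following theorem of Meyer (\cite{M}; see \cite[\S4]{KL}).
Let $\sigma$ be a tempered measure on $\R$ with locally finite support,
whose atoms take finitely many values. Suppose $\widehat\sigma$ is a
measure with $|\widehat\sigma|([-r,r])=O(r)$ as $r\to\infty$. Then the
set of atoms with a given value differs by a finite set from a finite
union of arithmetic progressions.

\begin{lemma}\label{meyer}
Let $\sigma:\R\to\Z$ have mass at most $K$, and let its spectrum have
$O(r)$ points in $[-r,r]$. Then $\sigma$ is a finite sum of periodic
integer-valued functions of mass at most $K$, with pairwise
incommensurable periods.
\end{lemma}

{\bf Proof.} Since $\sigma$ has finite mass and discrete spectrum,
$\widehat\sigma$ is a measure with bounded atoms. By Meyer's theorem,
$\sigma$ is a finite sum of periodic functions and a finitely supported
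function. The latter vanishes because $\widehat\sigma$ is atomic. Group
the terms with commensurable periods. The supports of different groups
meet in finite sets, which gives the bound on the mass. $\Box$

\medskip
The zero set of $\widehat f$ contains only $O(r)$ lines that meet the
disk of radius $r$ about $0$. Indeed, given finitely many such lines,
choose a unit vector $e$ such that at least half of them meet $\R e$ in
distinct points of norm at most $2r$. Then apply Jensen's formula to
$\widehat f(ze)$, which is bounded by $\widehat f(0)e^{2\pi D|z|}$. For
a unit vector $v$, put
$$Z_v=\{\eta\in\R:\widehat f(\xi)=0\mbox{ whenever }\xi\cdot v=\eta\}.$$
The next lemma plays the role of the slicing lemma of \cite{GT1}.

\begin{lemma}\label{slice}
Suppose $\omega$ has finite mass, $f*\omega=0$, and $\omega$ vanishes
on a half-plane with boundary parallel to $v$. Then the restriction of
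$\omega$ to any line parallel to $v$ has spectrum in $Z_v$.
\end{lemma}

{\bf Proof.} Let $v$ be vertical and the half-plane be $x<0$. For
$s>0$, put $f^s(y)=\int e^{-sx}f(x,y)\,dx$ and
$\omega^s=\sum e^{-sx}\omega(x,y)\delta_y$. Then $f^s*\omega^s=0$. If
$\eta\notin Z_v$, then by analyticity $\widehat{f^s}$ has no zero in a
fixed neighbourhood $U$ of $\eta$, for all $s$ in some interval of
positive numbers. Let $\phi$ be a Schwartz function with spectrum in
$U$. For these $s$,
$$\sum_xe^{-sx}\sum_y\omega(x,y)\overline{\phi(y)}=0.$$
By uniqueness of Laplace transforms, each inner sum vanishes. $\Box$

\medskip
If $p$ is a product of operators $\Delta_h$, we write $p_v$ for the
product of those factors with $h\in\R v$.

\begin{lemma}\label{greedy}
For each $K$ there is a finite product $p=\prod\Delta_h$, with all
$h\ne0$, having the following property for every $v$. If $\sigma$ is an
integer-valued function of mass at most $K$ on a line parallel to $v$,
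and $p_v\sigma$ has spectrum in $Z_v$, then $p_v\sigma=0$.
\end{lemma}

{\bf Proof.} We start with $p=1$ and modify it repeatedly, keeping the
steps $h$ pairwise independent over $\Q$. Suppose the property fails
for $v$ and $\sigma$. Lemma \ref{meyer} applies to $\sigma$, and one of
its summands $\sigma_1$ has $p_v\sigma_1\ne0$. Let $L$ be a period of
$\sigma_1$. If $p$ has a step $h\in\Q Lv$, put
$\sigma'=\Delta_h\sigma_1$. Otherwise put $\sigma'=\sigma_1$.

Every non-zero frequency $\eta$ of $\sigma'$ is a frequency of
$p_v\sigma$. So $\widehat f$ vanishes on the line $\xi\cdot v=\eta$.
This line is not contained in $\{\xi\cdot h'\in\Z\}$ for any step $h'$
of $p$. The function $\sigma'$ is non-zero and has $N\le KL$ atoms per
period. By the Vandermonde determinant, no $N$ consecutive Fourier
coefficients of $\sigma'$ vanish. Hence for large $r$ at least $r/K$ of
these lines meet the disk of radius $r$.

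Now replace $h$ by a common multiple of $h$ and $Lv$, or add the step
$Lv$ if there was no $h$. All the lines just found lie in
$\{\xi\cdot h'\in\Z\}$ for the new step $h'$, and for its multiples. So
different stages produce disjoint families of lines. By the bound
$O(r)$, the process stops. $\Box$

\begin{prop}\label{half}
For each $K$ there is a non-zero $p\in\RR$ with the following property.
If $\omega$ is integer-valued of mass at most $K$, $f*\omega=0$, and
$p\omega$ vanishes on a half-plane, then $p\omega=0$.
\end{prop}

{\bf Proof.} Take $p$ from Lemma \ref{greedy} for mass $2K$. We may
assume that $p\omega$ vanishes on a left half-plane. Let $v$ be
vertical, and write $p=p_v\Delta_{h_1}\cdots\Delta_{h_k}$ with
$h_i=(a_i,b_i)$. Changing the sign of a step multiplies $p$ by a unit,
so we may take $a_i>0$.

Suppose $p\omega\ne0$. Then no limit of vertical translates of
$p\omega$ is zero. Indeed, pairing these translates with a test
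function gives a bounded uniformly continuous function on $\R$. By
Lemma \ref{slice} it has discrete spectrum, so it is almost periodic.

For a translation-bounded measure $\mu$, let $M_i\mu$ be a Banach limit
of the sequence $\tau_{nh_i}\mu$, taken against test functions. The
operator $M_i$ commutes with translations, and $M_i\mu$ is
$h_i$-periodic. If $\Delta_{h_i}\mu$ vanishes on a left half-plane, so
does $(1-M_i)\mu$. Hence $p_v(1-M_1)\cdots(1-M_k)\omega$ vanishes on a
left half-plane. Expanding the product, we get
$$p_v\omega=p_v(\phi_1+\dots+\phi_k)\quad\mbox{on a left half-plane},$$
with translation-bounded $h_i$-periodic measures $\phi_i$.

The multiple recurrence theorem \cite{FW} says that commuting
homeomorphisms $S_1,\dots,S_k$ of a compact metric space have a point
$x$ and times $n_j\to\infty$ with $S_i^{n_j}x\to x$ for all $i$. Apply
it to the product of the vertical orbit closure of
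$(\omega,\phi_1,\dots,\phi_k)$ with $\R^k/\Z^k$. Here $S_i$ acts by
$\tau_{(0,-b_i/a_i)}$ on the first factor, and by adding
$(1/a_1,\dots,1/a_k)$ on the second. Replace our tuple by the resulting
one. All the properties above persist, and $n_j/a_i\to0$ modulo $1$.
Since $(n,0)=(0,-nb_i/a_i)+(n/a_i)h_i$, we have
$\tau_{(n_j,0)}\phi_i\to\phi_i$ for each $i$.

Let $\omega'$ be a limit point of $\tau_{(n_j,0)}\omega$. It is
integer-valued of mass at most $K$, it satisfies $f*\omega'=0$, and
$p_v\omega'=p_v\sum\phi_i$ everywhere. So $p\omega'=0$, and
$p_v(\omega-\omega')$ vanishes on a left half-plane. By Lemmas
\ref{slice} and \ref{greedy}, $p_v(\omega-\omega')=0$. Hence
$p\omega=0$, a contradiction. $\Box$

\medskip
The first step of the next proof is the compactness argument of Boyle
and Lind \cite{BL}.

\begin{theorem}\label{ann}
There are non-zero vectors $h_1,\dots,h_m$, pairwise independent over
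$\Q$, such that $\Delta_{h_1}\cdots\Delta_{h_m}1_A=0$ for every plate
$A$.
\end{theorem}

{\bf Proof.} By Corollary \ref{plates}(a), there is a non-zero product
$q$ of differences with $f*q1_A=0$ for all plates $A$. Choose $p$ as in
Proposition \ref{half}, with $K$ bounding the mass of all the functions
$q(1_A-1_{A'})$. Put $\nu_A=pq1_A$.

There is a radius $R$ such that $\nu_A=\nu_{A'}$ whenever the two
functions agree on a disk of radius $R$. If not, there are differences
$\nu_{A_k}-\nu_{A'_k}$ that vanish on arbitrarily large open disks and
are non-zero at a boundary point. Translate that point to $0$. Pass to
a subsequence along which the disks converge to a half-plane, and
$1_{A_k}$ and $1_{A'_k}$ converge pointwise. By Corollary
\ref{plates}(b), the limit contradicts Proposition \ref{half}.

In particular, for a fixed plate $A$ there are only finitely many
functions $\nu_B$ with $B\subset A$ a plate. We claim that for every
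plate $A'$ close enough to $A$, the function $\nu_{A'}$ is a finite sum
of translates $\tau_u\nu_B$ of these, with $|u|\le1$. Indeed, let
$A_k\to A$ and apply Theorem \ref{rigid}. Move the finitely many
clusters of $A$ near a large disk by their vectors $u_I^k$, and move
the rest of $A$ together with one of them. By part (2) of that theorem
the result is a plate. It agrees with $A_k$ on the disk, so it has the
same function $\nu$. This proves the claim.

By compactness there are $\nu_1,\dots,\nu_n$ among the $\nu_A$ such
that every $\nu_A$ equals $\sum c_j\nu_j$, where the $c_j\in\RR$
involve only translations of length at most one. Apply this to the
functions $\tau_h\nu_i$, where $|h|=2$. We get
$\tau_h\nu_i=\sum_jc_{ij}\nu_j$. By Cramer's rule,
$d=\det(\tau_h\,\mathrm{Id}-(c_{ij}))$ annihilates every $\nu_j$, and
hence every $\nu_A$. Also $d\ne0$, because its term $\tau_{nh}$ cannot
cancel.

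Now apply Lemma \ref{dil} to $dpq$. Rationally dependent steps can be
replaced by a common multiple. Repeated factors can then be dropped,
since $\Delta_h^2\phi=0$ implies $\Delta_h\phi=0$ for bounded $\phi$.
$\Box$

\section{Proof of the weak periodicity theorem}

Let $h_1,\dots,h_m$ be as in Theorem \ref{ann}. They may be replaced by
multiples at any time. A {\it lattice piece\/} is a set contained in
finitely many cosets of one lattice.

We will use the following remark twice. Let $O$ be an $h$-periodic set
whose indicator has finite mass, and let $h\notin\Q\Lambda$. Then $O$
meets each coset of the lattice $\Lambda$ in a set of zero upper Banach
density. Indeed, the translates of this intersection by $\Z h$ are
disjoint subsets of $O$.

\begin{lemma}\label{pieces}
Some tiling is a finite disjoint union of 1-periodic sets and lattice
pieces.
\end{lemma}

{\bf Proof.} Let $T$ be a tiling and $a=1_T$. For a bounded function
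$\phi$, let $M_j\phi(x)$ now denote a fixed Banach limit of
$\phi(x+nh_j)$. These operators are positive, commute with
translations, and do not increase mass. As before,
$(1-M_1)\cdots(1-M_m)a=0$. Put $\phi_j=M_ja$. Let $\Psi$ be the sum of
all the functions $M_{j_1}\cdots M_{j_r}a$ with $r\ge2$ distinct
indices. Then $|a-\sum\phi_j|\le\Psi$.

For any integers $n_l$, the function $\prod_{l\ne j}\Delta_{n_lh_l}a$
is $h_j$-periodic. So it equals $\prod_{l\ne j}\Delta_{n_lh_l}\phi_j$,
and the latter is integer-valued. Hence
$$\mbox{dist}(\phi_j(x),\Z)\le\sum_{S\ne\emptyset,\ j\notin S}
\phi_j\Big(x+\sum_{l\in S}n_lh_l\Big).$$
Taking Banach limits in each $n_l$ bounds the left side by $\Psi(x)$.
The set $O_j=\{\phi_j>1/2\}$ is $h_j$-periodic of finite mass, and we
obtain $|a-\sum1_{O_j}|\le(m+1)\Psi$.

Each term of $\Psi$ has finite mass and two periods that are
independent over $\Q$. So the set where it exceeds a positive constant
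is empty or a finite union of cosets of a lattice. Therefore
$a=\sum1_{O_j}$ outside finitely many lattice cosets $C$. We may assume
that these cosets are distinct, and that their lattices $\Lambda_C$ are
equal or incommensurable. We may also assume that $h_j\in\Lambda_C$
whenever $h_j\in\Q\Lambda_C$.

Remove from $O_j$ the cosets $C$ with $h_j\in\Lambda_C$. The sets
$O_j\cap C$, and the sets $C\cap C'$ with $C\ne C'$, then have zero
density. So their union misses arbitrarily large disks. On these disks
$T$ is the disjoint union of the $O_j$ and the sets $T\cap C$.
Translate the centres to $0$ and pass to a limit. $\Box$

\medskip
Choose such a tiling $T$ with as few lattice pieces as possible. Their
lattices are then pairwise incommensurable. Suppose there is a lattice
piece $B$, with lattice $\Lambda$, and put $C=B+\Lambda$. We may assume
that each $h_j$, and the chosen period of each 1-periodic piece, lies
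either in $\Lambda$ or outside $\Q\Lambda$. By moving points into $B$,
we may also assume that the pieces with period in $\Lambda$ avoid $C$.

Let $\Gamma$ be the countable group generated by $T$, $\Lambda$ and the
$h_j$. Regard the pieces as elements of $\{0,1\}^\Gamma$. Take an
invariant probability measure on the closure of the $\Lambda$-orbit of
the tuple of pieces, and let $A$ be the union of the pieces of a random
tuple. By Corollary \ref{plates}(b), $A$ is a plate. The other lattice
pieces of $T$, and the pieces with period outside $\Q\Lambda$, have
zero upper Banach density in every coset of $\Lambda$. So almost surely
they disappear. Thus $A\cap C$ is a limit of $\Lambda$-translates of
$B$, and $A\setminus C$ is weakly periodic with periods in $\Lambda$.

\begin{lemma}\label{rational}
Almost surely, $\Omega+A$ is invariant under a non-zero element of
$\Lambda$.
\end{lemma}

{\bf Proof.} By Corollary \ref{plates}(a), it suffices to fix $v$ with
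$\R v\cap\Lambda=\{0\}$ and to show that $A$ is almost surely not a
proper $v$-plate. Fix a large disk and a finite set $P\subset\Gamma$.
Consider the event that $A$ is a $v$-plate that meets this disk in $P$,
and suppose it has positive probability.

There are infinitely many elements of $\Lambda$ whose projections to
$v^\perp$ are distinct and as small as we like. Two of the
corresponding translates of the event intersect. Hence, on the
concentric disk with radius smaller by $D+1$, the set $\Omega+P$ has
arbitrarily small non-zero periods in $v^\perp$. It is also
$v$-invariant there, so it is null or conull there. As there are only
countably many $P$, the lemma follows. $\Box$

\medskip
The next lemma, and the combinatorial argument after it, adapt
\cite[Theorem 4.4 and \S5]{B}.

\begin{lemma}\label{dich}
Almost surely there is $N$ such that, in each coset of $N\Lambda$
contained in $C$, the set $A$ is 1-periodic or has density $1/2$.
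\end{lemma}

{\bf Proof.} Let $b=q1_A$, where $q\in\RR$. Suppose that $\Delta_hb=0$
almost surely, with $h\notin\Q\Lambda$. Then the expectation of $|b|$
has finite mass and is invariant under the non-discrete group
$\Lambda+\Z h$. So $b=0$ almost surely. We may therefore discard from
Theorem \ref{ann} all the $h_j$ outside $\Lambda$. The remaining ones
are pairwise non-parallel.

Let $\phi_j(x)\in[0,1]$ be the density of $A$ along $x+\Z h_j$. By the
ergodic theorem, it is the conditional expectation of $1_A(x)$ with
respect to the $h_j$-invariant events. In particular, almost surely
$\phi_j(x)=1_A(x)$ whenever $\phi_j(x)\in\{0,1\}$. These conditional
expectations $P_j$ commute, and $\prod(1-P_j)1_A=0$. Hence
$1_A-\sum\phi_j$ is invariant under a finite index subgroup of
$\Lambda$.

As in Lemma \ref{pieces}, $\prod_{l\ne j}\Delta_{n_lh_l}\phi_j$ is
integer-valued. So for a suitable $N$, on each coset of $N\Lambda$ the
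function $\phi_j$ depends on one integer linear form and is a
polynomial modulo $1$. Replacing $N$ by a multiple, we may assume that
$1_A-\sum\phi_j$ is constant on each such coset in $C$. We may also
assume that each polynomial is constant or has an irrational
non-constant coefficient. In the latter case, by Weyl's theorem,
$\phi_j$ is equidistributed in $[0,1]$ along every progression in the
coset that is transverse to $h_j$.

Fix a coset. If some $\phi_j$ is integer-valued on it, then
$1_A=\phi_j$ there, and $A$ is 1-periodic on it. Otherwise each
$\phi_j$ is constant or equidistributed. If all are constant, so is
$1_A$. Suppose $\phi_j$ is equidistributed. The density of $A$ on the
lines of the coset parallel to $h_j$ is $\phi_j+c$, for a constant $c$.
These densities lie in $[0,1]$, so $c=0$. Hence $A$ has density $1/2$
in the coset. $\Box$

\medskip
We also recall from \cite[Lemma 5.1]{B} that removing a weakly periodic
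set from a lattice leaves a weakly periodic set. To see this, merge
pieces until their periods $g_i$ are pairwise non-parallel. Then each
coset of $\bigcap_{i\ne j}(\Z g_i+\Z g_j)$ meets at most one piece.

\medskip
{\bf Proof of Theorem \ref{weak}.} Fix $A$ with all the almost sure
properties above. By the ergodic theorem we may require one more: for
every $g\in\Gamma$ and every $N$, the set
$\Gamma\setminus(A\cup(A+g))$ is empty or of positive density in each
coset of $N\Lambda$. We claim that $A\cap C$ is weakly periodic.

Take $N$ from Lemma \ref{dich}. Let $C_1,\dots,C_s$ be the cosets of
$N\Lambda$ in $C$ for which $B_l=A\cap C_l$ is not weakly periodic, and
suppose $s\ge1$. Each $B_l$ has density $1/2$ in $C_l$. The rest of $A$
is weakly periodic with periods in $N\Lambda$.

Let $W$ be the finite set of non-zero vectors of length at most $2D$ in
$\bigcup_{l,l'}(C_l-C_{l'})$. Choose a linear form $\theta$ that does
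not vanish on $W$. Then choose $x\in\Omega$, with $\theta(x)$ close to
its essential infimum, such that $x+g\notin\Omega$ for all $g\in W$
with $\theta(g)<0$. We may also assume that the disjointness of the
tiles, and the invariance in Lemma \ref{rational}, hold at every point
of $x+\Gamma$.

Classify the points $y\in C_l$ according to the tile, if any, that
covers $x+y$. The uncovered points, together with those covered by the
1-periodic pieces of $A$, form a weakly periodic set. The remaining
points are partitioned into the sets $B_{l'}+g$ with
$g\in C_l-C_{l'}$ and $x+g\in\Omega$. One of these sets is $B_l$, and
all the others have $\theta(g)>0$. Since $B_l$ is not weakly periodic,
there is at least one other. Together with $B_l$ it has density one, so
by our choice of $A$,
$$B_{l'}+g=C_l\setminus B_l,\qquad\theta(g)>0.$$
Applying this twice, we find for each $l$ an index $l''$ and a vector
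$g$ with $B_{l''}+g=B_l$ and $\theta(g)>0$. The map $l\mapsto l''$ has
a cycle, so some $B_l$ is 1-periodic. This contradiction proves the
claim.

Finally, choose $\lambda_k\in\Lambda$ with $B-\lambda_k\to A\cap C$.
Pass to a subsequence along which all the pieces of $T-\lambda_k$
converge as measures. The limit is a tiling as in Lemma \ref{pieces},
with fewer lattice pieces than $T$. This contradicts the choice of $T$.
So $T$ has no lattice pieces, and it is weakly periodic. $\Box$

\end{document}
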